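# The Caccetta–Häggkvist and Aharoni conjectures with vanishing additive error

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x=n/r$ be larger than an absolute constant. We prove that every $n$-vertex digraph of minimum out-degree $r$ has a directed cycle of length at most $\lceil x+x^{-1/11}\rceil$. We prove the same bound for rainbow cycles in an $n$-vertex graph with $n$ color classes of size $r$. The conjectured bound in both problems is $\lceil x\rceil$, and the best previous bounds uniform in $r$ were $x+73$ and $x+5000$. Thus both conjectures hold exactly, for every $r$, outside a set of ratios $x$ of density zero. We also show that the two conjectures are equivalent for large $x$.

## 1. Introduction

Graphs are simple, and digraphs have no loops or parallel arcs. Throughout, $x=n/r$.

Caccetta and Häggkvist [3] conjectured in 1978 that every $n$-vertex digraph of minimum out-degree at least $r$ has a directed cycle of length at most $\lceil x\rceil$. Aharoni [1] conjectured that every $n$-vertex edge-colored graph with $n$ color classes, each of size at least $r$, has a *rainbow* cycle (one with no repeated color) of length at most $\lceil x\rceil$. Coloring each arc by its tail shows that the second conjecture implies the first.

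**Previous results.** For digraphs, Chvátal and Szemerédi [4] proved the bound $x+2500$. Nishimura [10] improved it to $x+304$, and Shen [12] to $x+73$ in 2002. Shen [11] also proved the conjecture for $n\ge 2r^2-3r+1$.

For rainbow cycles, DeVos et al. [5] settled the case $r=2$. Hompe, Pelikánová, Pokorná and Spirkl [8] obtained length $\lceil x\rceil$ from classes of size $301r\log_2 r$, and Hompe and Spirkl [9] obtained it from classes of size $10^{11}r$. Hompe and Huynh [7] proved the bound $x+O(r^5\log^2r)$. Recently Hao, Lei, Liu and Xu [6] proved the bound $x+5000$, and the conjecture itself for $r\ge4$ and $n\ge\max\{10^5r,\,2r^2-3r+1\}$.

**New results.** We replace the additive constants by an error that tends to zero, uniformly in $r$. Call a digraph *$k$-free* if it has no directed cycle of length at most $k$.

**Theorem 1.** *There is an absolute constant $k_0$ such that, for $k\ge k_0$, every $k$-free digraph with $n$ vertices and minimum out-degree at least $r\ge 1$ satisfies*
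$$n>(k-k^{-1/11})\,r .$$

The conjectured bound is $n\ge kr+1$. It is attained by the $r$-th power of a directed cycle.

**Theorem 2.** *There is an absolute constant $x_0$ with the following property. Let $r\ge2$ and $x\ge x_0$, and let $G$ be an $n$-vertex graph with $n$ color classes of exactly $r$ edges each. Then either $G$ has a rainbow cycle of length at most $0.95x$, or the color classes are stars with $n$ distinct centers.*

**Corollary 3.** *For all sufficiently large $x$ and all $r$, both conjectures hold with $\lceil x+x^{-1/11}\rceil$ in place of $\lceil x\rceil$. In particular, for such $x$:*

- *both conjectures hold exactly unless $\lceil x\rceil-x<x^{-1/11}$;*
- *both always hold with $\lceil x\rceil+1$.*

*Proof.* Put $k=\lceil x+x^{-1/11}\rceil$. For a $k$-free digraph, Theorem 1 would give $x>k-k^{-1/11}\ge x$, which is impossible.

In the rainbow problem the case $r=1$ is trivial. For $r\ge2$, keep exactly $r$ edges of each color and apply Theorem 2. If the classes are stars with distinct centers, orient each star away from its center. Every directed cycle is then rainbow, so the digraph bound applies. ∎

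The same argument shows that, for $x\ge x_0$, the two conjectures are equivalent for each pair $(n,r)$. With [11], this proves Aharoni's conjecture for $r=3$ and all large $n$, a case not covered by [6].

We do not prove the full conjectures. Our results say nothing about small $x$, including the triangle case. They also leave a gap of one when $x$ is an integer or lies just below one.

**Idea of the proof of Theorem 1.** One would like to find $k$ disjoint breadth-first layers of size $r$. The obstacle is visible in the known iterated extremal examples (see [2]). Replace each vertex of a directed $(k+1)$-cycle by an extremal digraph of out-degree $d$. Each part then has only $r-d$ vertices, where $d\approx r/k$. Over $k$ layers these deficits add up to about $r$.

We show that the deficits can be repaid. Directly behind a layer with deficit $d$ there are about $kd$ vertices that send almost all their arcs into that layer (Lemma 5). We choose the largest deficit, in a suitable sense, and go once around the digraph starting there. These $kd$ vertices are then counted in addition to the $k$ layers, and they cancel the total loss up to $o(r)$.

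## 2. Two consequences of Shen's theorem

Write $N^+(v)$ for the out-neighborhood of $v$, and $B_j(v)=\{w:\operatorname{dist}(v,w)\le j\}$, where dist is directed distance. The only outside result used for Theorem 1 is Shen's bound [12], in the following form.

$$\text{A nonempty $k$-free digraph of minimum out-degree at least $d$ has at least $(k-73)d$ vertices.}\tag{1}$$

A deduction similar to the next lemma appears in [6].

**Lemma 4.** *Let $v$ be a vertex of a $k$-free digraph, let $1\le j\le k$, and let $d$ be a positive integer. If every vertex of $B_{j-1}(v)$ has out-degree at least $d$, then $|B_j(v)\setminus\{v\}|\ge(j-74)d$.*

*Proof.* Let $X=B_j(v)\setminus\{v\}$. Keep the arcs leaving $X\cap B_{j-1}(v)$. Their heads lie in $X$, since the digraph is $k$-free. Add disjoint sets $W_1,\dots,W_{k+1-j}$ of $d$ new vertices each. Add all arcs from the vertices at distance exactly $j$ from $v$ to $W_1$, from each $W_i$ to $W_{i+1}$, and from $W_{k+1-j}$ to $N^+(v)$.

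Every out-degree is at least $d$. A cycle through a new vertex visits every $W_i$ and at least $j$ vertices of $X$, so the new digraph is $k$-free. By (1), $|X|+(k+1-j)d\ge(k-73)d$. ∎

The next lemma shows that (1) remains almost true when only vertices of small out-degree are counted.

**Lemma 5.** *Let $H$ be a $k$-free digraph with $s\ge1$ vertices and minimum out-degree $d$. Let $K$ be the set of vertices of out-degree at most $h$, where $h>0$. Then, for every positive integer $m$,*
$$|K|+se^{-mh/s}\ge(k-73-2m)\,d .$$

*Proof.* Assume $d\ge1$. Choose vertices $f_1,\dots,f_m$ independently and uniformly. A vertex outside $K$ has no $f_i$ as an out-neighbor with probability at most $e^{-mh/s}$. So we can fix the $f_i$ and a set $K'\supseteq K$ with $|K'|\le|K|+se^{-mh/s}$, such that every $z\notin K'$ has an arc to some $f_{i(z)}$.

Define a digraph $H'$ on $K'$ together with new disjoint sets $A_i,F_i$ $(1\le i\le m)$, each of size $d$. Add all arcs from $A_i$ to $F_i$. A vertex of $K'$ *represents* itself, and a vertex of $F_i$ represents $f_i$. Whenever $p$ represents $u$ and $uz$ is an arc of $H$, add:

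- the arc $pz$, if $z\in K'$;
- all arcs from $p$ to $A_{i(z)}$, if $z\notin K'$.

Every out-degree in $H'$ is at least $d$. Given a cycle of $H'$, replace each vertex of $F_i$ by $f_i$, and each vertex of $A_i$ by a vertex $z$ that gave rise to the arc entering it. This gives a closed walk in $H$ of the same length. Hence $H'$ is $k$-free, and (1) gives $|K'|+2md\ge(k-73)d$. ∎

## 3. Proof of Theorem 1

Throughout this section $k$ is large and all implied constants are absolute. Put
$$\eta=k^{-1/10},\qquad c=\lceil k^{4/5}\rceil,\qquad\text{so that}\qquad c/k=\Theta(\eta^2),\quad \sqrt k/c=\Theta(\eta^3).$$

Let $D$ be a $k$-free digraph on $V$. After deleting arcs, we may assume that every out-degree is exactly $r$. The *mass* of $X\subseteq V$ is $\mu(X)=|X|/r$. The *degree* of $v$ in $X$ is $\deg_X(v)=\mu(N^+(v)\cap X)$. We shall prove
$$\mu(V)\ge k-O(\eta\log k),$$
which implies the theorem. We may assume $\mu(V)\le k$.

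### 3.1. Basic estimates

By Lemma 4,
$$\mu(B_j(v)\setminus\{v\})\ge j-74\qquad(v\in V,\ 0\le j\le k).\tag{2}$$

For nonempty $X\subseteq V$ put
$$\delta(X)=\min_{v\in X}\deg_X(v),\qquad K(X)=\{v\in X:\deg_X(v)\le\eta\}.$$
Suppose $\mu(X)\le1000c$. Lemma 5 for $D[X]$, with $h=\eta r$ and $m=\lceil2000c\,\eta^{-1}\ln k\rceil$, gives
$$\mu(K(X))+1/k\ \ge\ \bigl(1-O(\eta\log k)\bigr)\,k\,\delta(X).\tag{3}$$
In particular,
$$\delta(X)\le \frac{2(\mu(K(X))+1)}{k}=O(\eta^2),\tag{4}$$
so the minimum $\delta(X)$ is attained in $K(X)$.

Call $v$ *lean* if $\mu(B_{ic}(v))\le ic+\sqrt k$ for $i=1,\dots,400$. A lean vertex satisfies $\mu(B_j(v))\le j+2c$ for all $j\le400c$.

For $j\le k$, the vertices $u$ with $\operatorname{dist}(u,v)\le j$ lie outside $B_{k-j}(v)\setminus\{v\}$. By (2), they have mass at most $j+74$. Double counting gives
$$\text{the average of $\mu(B_j(u))$ over $u\in V$ is at most $j+74$.}\tag{5}$$
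By (2), (5) and Markov's inequality, the proportion of vertices that are not lean is $O(1/\sqrt k)$. Their total mass is therefore $O(\sqrt k)$.

### 3.2. Starts and layers

A *start* is a pair $(A,y)$ such that $y\in A$ is lean, $\mu(A)\le400c$, and every vertex of $A$ has degree at least $1/2$ in $A\cup N^+(y)$.

Given a start, put $S_j=A\cup B_j(y)$ for $0\le j\le101c$. The *layers* are $L_j=S_j\setminus S_{j-1}$ for $j\ge1$. For $j\ge1$:

- every vertex of $S_{j-1}$ has degree at least $1/2$ in $S_j$, so $K(S_j)\subseteq L_j$;
- every vertex of $L_j$ has all its out-neighbors in $S_{j+1}$.

Put $\delta_j=\delta(S_j)$. Considering a vertex that attains $\delta_j$, we see that
$$\sigma_j:=\mu(L_{j+1})-1+\delta_j\ \ge\ 0\qquad(j\ge1).$$
Since $\mu(L_1)=1-\deg_A(y)$, for $1\le t\le101c$ we have
$$\mu(B_t(y)\setminus A)=t-\deg_A(y)+\sum_{j=1}^{t-1}(\sigma_j-\delta_j).\tag{6}$$
Set $\sigma_0=0$. Then $\mu(L_j)\le1+\sigma_{j-1}$, and (4) gives $\delta_j\le(4+2\sigma_{j-1})/k$. Hence
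$$\mu(B_t(y)\setminus A)\ge t-\deg_A(y)-O(\eta^2)+\frac12\sum_{j=1}^{t-1}\sigma_j.\tag{7}$$

A start is *tight* if $\mu(A)\le200c$ and $\sum_{j<100c}\sigma_j\le\eta$. Let $\delta^*$ be the maximum of $\delta_i$ over all tight starts and all $1\le i\le11c$. If there is no tight start, put $\delta^*=0$. In either case $\delta^*\le5/k$.

### 3.3. Moving to a new start

Estimate (3) applies only to sets of mass $O(c)$. We therefore go around $D$ in steps of length $O(c)$.

**Lemma 6.** *Let $y$ be lean and let $a\in\{11c,101c\}$. There are an integer $t$ with $a-c\le t<a$ and a vertex $y'$ such that:*

*(a) $(B_t(y),y')$ is a start, and $\deg_{B_t(y)}(y')=O(\eta^3)$;*

*(b) all $z\in B_t(y)$ outside a set of mass at most $3c$ satisfy $\operatorname{dist}(z,y')\le t+c$.*

We call $(t,y')$ a *short step* from $y$ if $a=11c$, and a *long step* if $a=101c$.

*Proof.* Put $B=B_a(y)$, $\theta(z)=\operatorname{dist}(y,z)$ and $\Lambda_j=\theta^{-1}(j)$. Write $z\prec w$ if $z\ne w$ and $\theta(z)+\operatorname{dist}(z,w)\le a$. In that case $z,w\in B$. Since $2a\le k$, we cannot have both $z\prec w$ and $w\prec z$.

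By (2), the pairs with $z\prec w$ have $(\mu\times\mu)$-mass at least
$$\frac1r\sum_{z\in B}(a-\theta(z)-74)=\sum_{j=0}^{a-1}\mu(B_j(y))-74\mu(B)\ge \frac{a^2}2-O(c).$$
As $\mu(B)\le a+\sqrt k$, the incomparable pairs in $B\times B$ have mass $O(c\sqrt k)$. Call $w\in B$ *bad* if it is not lean, or if the vertices of $B$ incomparable with it have mass more than $c$. The bad vertices have total mass $O(\sqrt k)$.

Applying (4) to $B_{j-1}(y)$ gives $\mu(\Lambda_j)\ge1-O(\eta^2)$ for $1\le j\le a$. By (2), the sets $\Lambda_{a-c},\dots,\Lambda_a$ have total mass at most $c+\sqrt k+75$. So only $o(c)$ of them have mass more than $5/4$. We can therefore choose $t\in[a-c,a)$ such that $\Lambda_t$ and $\Lambda_{t+1}$ each have mass at most $5/4$, and the bad vertices of $\Lambda_t$ have mass $O(\sqrt k/c)=O(\eta^3)$.

Let $X$ be $B_t(y)$ with the bad vertices of $\Lambda_t$ removed. Vertices of $B_{t-1}(y)$ have degree $1-O(\eta^3)$ in $X$, so $K(X)\subseteq\Lambda_t$. By (4), some $y'\in\Lambda_t$ that is not bad has $\deg_X(y')\le5/k$. Thus $\deg_{B_t(y)}(y')=O(\eta^3)$. It follows that $\mu(\Lambda_{t+1}\setminus N^+(y'))\le1/2$, which proves (a).

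If $z\prec y'$, then $\operatorname{dist}(z,y')\le a\le t+c$. The vertices $z$ with $y'\prec z$ lie in $B_c(y')$, which has mass at most $c+\sqrt k$. Those incomparable with $y'$ have mass at most $c$. This proves (b). ∎

### 3.4. Growth of long balls

**Lemma 7.** *Let $(t_1,y_2)$ be a short step from a lean vertex $y_1$, and let $T$ be an integer with $k/3\le T\le k-30c$. Then $P=B_{T-t_1}(y_2)\setminus B_{t_1}(y_1)$ satisfies*
$$\mu(P)\ge T-t_1-k\delta^*-O(\eta).$$
*Moreover, a tight start exists.*

*Proof.* Construct successive steps $(t_l,y_{l+1})$ from $y_l$, and write $C_l=B_{t_l}(y_l)$. Take step $l$ to be short if $l\le30$ or if the start $(C_{l-1},y_l)$ is tight. Otherwise take it to be long. Stop when the total length reaches $T$, and decrease the last radius $t_m$ so that $t_1+\dots+t_m=T$. Then $m=\Theta(\eta^{-2})$.

By (6), (7) and Lemma 6(a), for $2\le l\le m$,
$$\mu(C_l\setminus C_{l-1})\ge
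\begin{cases}
t_l-O(\eta^2)&\text{always},\\
t_l(1-\delta^*)-O(\eta^3)&\text{if $30<l<m$ and step $l$ is short},\\
t_l+\eta/3&\text{if $30<l<m$ and step $l$ is long}.
\end{cases}\tag{8}$$
In the last case $\mu(C_{l-1})\le103c$, so the failure of tightness means that $\sum_{j<100c}\sigma_j>\eta$.

We claim that $C_l\cap C_p=\emptyset$ whenever $p\ge l+2$. Suppose $z\in C_l\cap C_p$, and put $s=t_l+t_{l+1}$. By (2) and (8), $\mu(C_l\cup C_{l+1})\ge s-75$. By Lemma 6(b), there is a set $E\subseteq C_l\cup C_{l+1}$ of mass at least $s-75-6c$ whose vertices all reach $y_{l+2}$ within $s+c$ steps.

Both $E$ and $B_s(z)\setminus\{z\}$ lie in $B_{s+t_l}(y_l)$, which has mass at most $s+t_l+2c$. Their masses sum to at least $2s-149-6c$. This is larger than $s+t_l+2c$, because $t_{l+1}\ge10c$. So the two sets meet, and there is a walk of positive length at most $2s+c$ from $z$ to $y_{l+2}$.

Returning to $z$ through $y_{l+2},\dots,y_p$ gives a closed walk of positive length at most
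$$2s+c+t_{l+2}+\dots+t_p\ \le\ T+s+c-(t_1+\dots+t_{l-1}).$$
If $l\le29$, then $s+c\le23c$. If $l\ge30$, then $s+c\le203c\le t_1+\dots+t_{l-1}$. In both cases the length is at most $k$, a contradiction. This proves the claim.

The sets $C_l\setminus C_{l-1}$, for $2\le l\le m$, are therefore disjoint subsets of $P$. Summing (8) gives the stated bound.

Finally, suppose there is no tight start, and take $T=\lfloor k/2\rfloor$. By (2), (5) and Markov's inequality, we can choose a lean $y_1$ with $\mu(B_T(y_1))\le T+300$. All steps after the thirtieth are long. So (2) and (8) give $\mu(B_T(y_1))\ge T-75+\Omega(1/\eta)$, a contradiction. ∎

### 3.5. Recovering the loss

Fix a tight start and an index $1\le i\le11c$ with $\delta_i=\delta^*$. From now on $S_j$ and $L_j$ refer to this start, and all layer indices are at most $60c$. Put $K=K(S_i)\subseteq L_i$. By (3),
$$\mu(K)\ge k\delta^*-O(\eta\log k).\tag{9}$$

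For $j\ge2$ put $e_j=|\mu(L_j)-1|+10/k$. Tightness gives
$$\sum_{j=2}^{60c}e_j\le\eta+O(\eta^2)\le2\eta .$$
A *rising path* is a directed path whose successive vertices lie in successive layers. The following facts hold for $j\ge2$.

**(F1)** *If $U\subseteq L_j$ and $\mu(U)>e_j$, then some $u\in U$ has degree at most $10/k$ in $S_{j-1}\cup U$.*

To see this, put $X=S_{j-1}\cup U$. Then $K(X)\subseteq L_{j-1}\cup U$, which has mass at most $4$. By (4), some vertex of $L_{j-1}\cup U$ has degree at most $10/k$ in $X$. It is not in $L_{j-1}$, since every vertex there has degree at least $1-\mu(L_j\setminus U)>10/k$ in $X$.

**(F2)** *Suppose $U,R\subseteq L_j$, that $\mu(U)>e_j$, and that $R$ is disjoint from $U\cup N^+(U)$. Then*
$$\mu(N^+(U)\cap L_{j+1})\ge\mu(U)+\mu(R)-e_j.$$

Indeed, apart from mass $10/k$, the out-neighbors of the vertex given by (F1) lie in $L_j\setminus(U\cup R)$ or in $L_{j+1}$. Iterating (F2) with $R=\emptyset$ gives the next fact.

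**(F3)** *If $U\subseteq L_j$ and $\mu(U)>2\eta$, then rising paths from $U$ reach mass at least $\mu(U)-2\eta$ in each later layer.*

Call $z\in L_j$ *backward* if $\deg_{S_{j-1}}(z)>\eta$. Taking $U$ in (F1) to be the set of these vertices gives the last fact.

**(F4)** *The backward vertices of $L_j$ have mass at most $e_j$.*

**Choosing $y_1$.** Choose $J\in[i+30c,\,i+31c]$ so that the vertices of $L_J$ that are not lean have mass at most $\eta$. This is possible because such vertices have total mass $O(\sqrt k)$. Let
$$W=\{w\in L_{J-1}:\deg_{S_{J-1}}(w)\le41\eta\}.$$
Then $\mu(W)\ge40\eta$. Otherwise (F1), applied to $L_{J-1}\setminus W$, would produce a further member of $W$.

Each $w\in W$ has arcs to all of $L_J$ except mass at most $43\eta$. Hence the vertices of $L_J$ that receive arcs from less than half of $W$ have mass at most $86\eta$. Remove these from $L_J$, together with the vertices that are not lean, and apply (F1) to the rest. We obtain a lean vertex $y_1\in L_J$ such that:

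- $\deg_{S_J}(y_1)\le88\eta$;
- the in-neighbors of $y_1$ in $L_{J-1}$ have mass at least $20\eta$.

Since $\mu(L_{J+1}\setminus N^+(y_1))=O(\eta)$ and $\mu(S_J)\le400c$, the pair $(S_J,y_1)$ is a start. So (7) gives
$$\mu(B_t(y_1)\setminus S_J)\ge t-O(\eta)\qquad(1\le t\le11c).\tag{10}$$
Let $(t_1,y_2)$ be a short step from $y_1$.

**Lemma 8.** *Let $Y$ consist of $K$ and all vertices of $L_{i+1}\cup\dots\cup L_J$ that are not backward. Every $z\in Y$ satisfies*
$$\operatorname{dist}(z,y_2)\le J-i+t_1 .$$

*Proof.* For $2\le j<J$, let $R_j$ be the set of vertices of $L_j$ with a rising path to $y_1$. Then $\mu(R_{J-1})\ge20\eta$. Rising paths from $L_j\setminus R_j$ avoid $R_{J-1}$, so (F3) gives $\mu(L_j\setminus R_j)\le\mu(L_{J-1})-18\eta$. Therefore
$$\mu(R_j)\ge16\eta\qquad(2\le j<J).$$
Since $\operatorname{dist}(y_1,y_2)\le t_1$, in the first two cases below it suffices to show that $\operatorname{dist}(z,y_1)\le J-i$.

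*Case 1: $z\in K$.* The vertex $z$ has arcs to all of $L_{i+1}$ except mass at most $3\eta$. So it has an arc to $R_{i+1}$, and $\operatorname{dist}(z,y_1)\le J-i$.

*Case 2: $z\in L_j$ with $i<j\le J-c$.* We show that $\operatorname{dist}(z,y_1)\le J-j+1$. Suppose not. Then $B_{s+1}(z)$ avoids $R_{j+s}$ for $0\le s<c$.

Put $U_s=B_s(z)\cap L_{j+s}$. Since $z$ is not backward and has no arc to $R_j$,
$$\mu(U_1)\ge1-\eta-\mu(L_j\setminus R_j)\ge13\eta .$$
For $1\le s<c$, the set $U_s\cup N^+(U_s)$ avoids $R_{j+s}$. By induction, (F2) gives $\mu(U_{s+1})\ge\mu(U_s)+14\eta$. For $s=\lceil1/\eta\rceil<c$ we obtain $\mu(U_s)\ge13$. This is impossible, because $U_s$ lies in a single layer.

*Case 3: $z\in L_j$ with $J-c<j\le J$.* The vertex $z$ has degree at least $0.49$ in $L_j$ or in $L_{j+1}$. By (F3), $B_{11c}(z)$ contains mass at least $0.4$ of each of $L_{J+1},\dots,L_{J+10c}$.

These layers have total mass at most $10c+2\eta$. They contain $B_{10c}(y_1)\setminus S_J$, which has mass at least $10c-O(\eta)$ by (10). Since $t_1\ge10c$,
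$$\mu\bigl(B_{11c}(z)\cap B_{t_1}(y_1)\bigr)\ge4c-1>3c .$$
Lemma 6(b) now gives $\operatorname{dist}(z,y_2)\le11c+t_1+c\le J-i+t_1$. ∎

### 3.6. The final count

Put $T=k-(J-i)$, and consider the three sets
$$Y\subseteq S_J,\qquad B_{t_1}(y_1)\setminus S_J,\qquad P=B_{T-t_1}(y_2)\setminus B_{t_1}(y_1).$$
The middle set is disjoint from the other two by definition. A vertex of $Y\cap P$ would differ from $y_2$, since $y_2\in B_{t_1}(y_1)$. By Lemma 8 it would lie with $y_2$ on a closed walk of length at most $(J-i+t_1)+(T-t_1)=k$. So $Y$ and $P$ are also disjoint.

By (F4) and (9),
$$\mu(Y)\ge\mu(K)+J-i-4\eta\ge k\delta^*+J-i-O(\eta\log k).$$
Adding the bounds from (10) and Lemma 7, we get
$$\mu(V)\ \ge\ (k\delta^*+J-i)+t_1+(T-t_1-k\delta^*)-O(\eta\log k)\ =\ k-O(\eta\log k).$$
Since $\eta\log k=o(k^{-1/11})$, Theorem 1 follows. ∎

## 4. Proof of Theorem 2

We follow the method of Hao, Lei, Liu and Xu [6], which builds on [7, 9]: delete vertices while keeping every color, then contract a forest with random roots. Lemma 9 and Cases 3 and 4 below adapt their arguments. The new points are in Cases 0–2, which avoid any additive loss.

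We use the following result of [6], where loops and pairs of parallel edges count as cycles.

> A multigraph with at least $q\ge1$ more edges than vertices, and with nonnegative edge weights of sum $M$, has a cycle of weight at most $w(q)M$, where $w(q)=\dfrac{2\log_2(q+1)}{3q}$.

Note that $w(1)=2/3$. For a nonempty multigraph the statement also holds for $q=0$, with $w(0)=1$.

Let $x$ be large, let $V=V(G)$, and suppose that $G$ has no rainbow cycle of length at most $0.95x$.

Call $u$ a *center* if some color has at least $0.9r$ edges at $u$. Fix one such color, and call its edges at $u$ the *star* of $u$. Distinct centers have distinct colors, because $1.8r-1>r$. Let $U$ be the set of centers, and put $Z=V\setminus U$ and $t=|Z|$. Exactly $t$ colors belong to no center. Call them *spare*. For each $v\in Z$, every color has more than $r/10$ edges avoiding $v$.

**Lemma 9.** *Let $V'\subseteq V$. Let $D'$ be the digraph on $V'$ with arcs from each center in $V'$ to the leaves of its star in $V'$. Suppose that:*

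- *$F$ is a set of $b\ge1$ edges inside $V'$ with distinct colors, none of which is the color of a center in $V'$;*
- *$q:=b-|V'\cap Z|\ge0$;*
- *$\omega:V'\to\mathbb Z_{\ge0}$ and $d>0$ satisfy $\omega(N^+_{D'}(u))\ge d$ whenever the distance in $D'$ from $u$ to $V'\cap Z$ is at least $3$ (possibly infinite);*
- *$\lambda:=\omega(V')/d$ satisfies $\lambda+b\le x^2(q+1)$.*

*Then*
$$0.95x<w(\lceil q/2\rceil)\,(1.03\lambda+4\cdot10^4b).\tag{11}$$

*Proof.* Directed cycles of $D'$ are rainbow, so $D'$ is $k$-free for $k=\lfloor x/2\rfloor$. Put $\gamma=10^{-4}$. Sample each center $u\in V'$ independently with probability $1-e^{-\gamma\omega(u)/d}$. The expected number sampled is at most $\gamma\lambda$.

Let $S$ consist of $V'\cap Z$ and the sampled centers. Let $\ell(v)$ be the distance in $D'$ from $v$ to $S$. For a center $u$, let $\ell^+(u)\ge\ell(u)$ be the distance from $u$ to $S\setminus\{u\}$. This is independent of whether $u$ is sampled. We claim that
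$$\Pr(\ell^+(u)>j)\le e^{-\gamma(j-75)}\qquad(0\le j\le k).$$

We may assume that $j>75$ and that no vertex of $Z$ is within distance $j$ of $u$. Then every vertex of $B_{j-2}(u)$ has an out-neighborhood of weight at least $d$. Replace each $v\ne u$ by $\omega(v)$ copies and apply Lemma 4. This gives $\omega(B_{j-1}(u)\setminus\{u\})\ge(j-75)d$, which proves the claim. Summing over $j$ gives $\mathbb E\min\{\ell^+(u),k\}\le76+1/\gamma\le1.01/\gamma$.

Each $v\notin S$ with $\ell(v)<\infty$ keeps the first edge of a shortest path to $S$. These edges form a forest rooted at $S$. Define the *links* to be:

- the edges of $F$, omitting any that has an end with $\ell>k$;
- for each sampled $u$, the first edge of a shortest path from $u$ to $S\setminus\{u\}$, omitted if $\ell^+(u)>k$.

The forest and the links together are rainbow. Without omissions there would be $|S|+q$ links. The expected number of omissions is at most $(\lambda+2b)e^{-\gamma(k-75)}=o(q+1)$.

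Give a link $yz$ the weight $1+\ell(y)+\ell(z)$. The link of a sampled $u$ has weight at most $\ell^+(u)$. So the expected total weight is at most $1.01\lambda+3\cdot10^4b$. By Markov's inequality, some outcome has at most $\lfloor q/2\rfloor$ omissions and total weight at most $1.03\lambda+4\cdot10^4b$.

Contract each tree of the forest. The links become a multigraph on $S$ with at least $|S|+\lceil q/2\rceil$ edges. Each of its cycles lifts to a rainbow cycle of $G$ whose length is at most the weight of that cycle. The quoted result gives (11). ∎

We now distinguish five cases, which together cover all values of $t$ and $r$. Unless stated otherwise, $\omega\equiv1$.

**Case 0: $t=0$.** If every color class is the star of its center, we are done. Otherwise the color of some center $u$ has an edge avoiding $u$, which forces $r\ge10$. Take $V'=V\setminus\{u\}$, let $F$ consist of that edge, and put $d=0.8r$. Then $q=1$ and $\lambda\le1.25x$. The right side of (11) is at most $0.86x+O(1)$, a contradiction.

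**Case 1: $1\le t\le r/100$.** If an edge of a spare color has both ends in $U$, take $V'=U$ and let $F$ consist of that edge.

Otherwise, note that at most $t^2/2\le tr/200$ of the $tr$ edges of spare colors lie inside $Z$. So some $v\in Z$ sends more than $0.9r$ of them to $U$. Two of these have different colors, since $v$ is not a center. Take $V'=U\cup\{v\}$ and let $F$ consist of these two edges.

In both situations $q=1$, $b\le2$, and we may take $d=0.8r$. This gives the same contradiction as in Case 0.

**Case 2: $1\le t\le10^{-7}x$.** Fix $v\in Z$. Let $F$ contain one edge avoiding $v$ from each spare color. Let $W$ be the set of centers whose star has $v$ as a leaf, and put $d=0.9r$.

- If $|W|\le n/5$, take $V'=V\setminus\{v\}$. Start with unit weights, and for each $u\in W$ add $1$ to the weight of another leaf of its star. Then $q=1$ and $\lambda\le4x/3$.
- If $|W|>n/5$, take $V'=V$, with $\omega=0$ on $W$ and $\omega=1$ elsewhere. A vertex at distance at least $3$ from $Z$ has no out-neighbor in $W$, so Lemma 9 applies. Here $q=0$ and $\lambda\le8x/9$.

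In both situations the right side of (11) is less than $0.93x$, a contradiction.

The last two cases use an observation from [6, 7]. Let $E$ be a nonempty set of edges such that no vertex of $Z$ meets all of them. Sample vertices of $Z$ independently, each with probability at most $p$. Then
$$\Pr(\text{the sample meets every edge of }E)\le4p^2.\tag{12}$$
Indeed, the sample must contain an end $u$ of one fixed edge, and also an end of a fixed edge avoiding $u$.

**Case 3: $t>10^{-7}x$ and $r\le x^{10}$.** Sample each vertex of $Z$ with probability $p\le1/16$. Then make two kinds of removal from the sample.

- For each spare color all of whose edges meet the sample, remove both ends of one of its edges. By (12), this removes at most $8tp^2$ vertices in expectation.
- For each star with more than half of its leaves sampled, remove all its leaves. A star with $m\ge\max\{2,0.9r\}$ leaves needs this with probability at most $2^mp^{\lfloor m/2\rfloor+1}=O(2^{-m}p^2)$. There are at most $n<10^7rt$ stars, so this removes $O(tp^2)$ vertices in expectation.

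For a small absolute constant $p$, some outcome leaves a set $Q$ with $|Q|\ge pt/2$. Take $V'=V\setminus Q$ and $d=0.4r$. Let $F$ contain one edge avoiding $Q$ from each spare color. Then $q=|Q|=\Omega(t)$, $b=t$ and $\lambda=O(t)$. Since $t\le n\le x^{11}$, the right side of (11) is $O(\log x)$, a contradiction.

**Case 4: $t>r/100$ and $r>x^{10}$.** Here $n<r^{1.1}$. Consider the leaf set of each star. Also, for each spare color and each $v\in Z$, consider the set of ends of the edges of that color that avoid $v$. These are at most $2n^2$ sets, each of size at least $\sqrt{r/10}$. A random choice gives a set $S$ meeting all of them, with $|S|=O(n\log n/\sqrt r)\le r^{0.7}$.

Restrict each spare color to its edges that meet $S$. By the choice of $S$, (12) applies to each restricted class. Sample $Z\setminus S$ with probability $p=1/32$, and make the first kind of removal from Case 3 for the restricted classes. Some outcome leaves a set $Q$ with
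$$|Q|\ge p(t-|S|)-8tp^2=\Omega(r).$$

Every color now has an edge that meets $S$ and avoids $Q$. For the color of a center, use the edge to a leaf in $S$. Choose one such edge of each color. This gives a rainbow graph with $n$ edges on $n-|Q|$ vertices.

Contract one edge at each non-isolated vertex outside $S$. The result is a multigraph on $S$ with at least $|Q|=\Omega(r)$ edges. By the Moore bound, a graph on $S$ with no cycle of length at most $6$ has $O(|S|^{4/3})=o(r)$ edges. So the multigraph has a cycle of length at most $6$. It lifts to a rainbow cycle of length at most $12$, a contradiction.

This proves Theorem 2. ∎
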